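\documentclass[reqno]{amsart}

\usepackage{enumitem}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dip}{\upsilon}
\newcommand{\Wr}{\mathsf{w}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

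\numberwithin{equation}{section}

\begin{document}

\title[One-sided spectral estimates]{One-sided spectral estimates for canonical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the $k$-th positive and the $k$-th negative point of the spectrum of an arbitrary $2\times2$ canonical system, separately and up to a universal factor, in terms of its Hamiltonian. The decisive quantity is the local distance of the coefficients from the cone of monotone functions. This yields criteria for a spectral gap on one side of zero, for discreteness of the spectrum on one half-line, and for semiboundedness. As applications, we extend theorems of Kac--Krein, Hille--Nehari and Muckenhoupt to weights of arbitrary sign, and we bound from both sides the number of negative eigenvalues of Schr\"odinger operators with real distributional potentials.
\end{abstract}

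\maketitle

\section{Introduction}\label{sec:int}

As long as the mass distribution $\omega$ is a non-negative measure, much of the spectrum of the string
\be\label{eq:string}
-y''=z\,y\,\omega,\qquad y(0)=0,
\ee
on $[0,\infty)$ can be read off from $\omega$. In 1958, I.\ S.\ Kac and M.\ G.\ Krein \cite{kk} showed, in an equivalent form, that the bottom $\lambda_1$ of the spectrum obeys
\be\label{eq:KK}
B\le \frac1{\lambda_1}\le 4B,\qquad B=\sup_{x>0}\,x\,\omega([x,\infty)),
\ee
and that the spectrum is discrete precisely when $x\,\omega([x,\infty))\to0$ as $x\to\infty$. The same expression appears in the oscillation theorems of E.\ Hille \cite{hille} and Z.\ Nehari \cite{neh}, and in B.\ Muckenhoupt's description \cite{muck} of the weights in Hardy's inequality.

If $\omega$ changes sign, then the spectrum occupies both half-lines and one would like to know each of its two parts. For an integrable weight on a bounded interval, F.\ V.\ Atkinson and A.\ B.\ Mingarelli \cite{am} proved that the numbers of eigenvalues in $(0,\lambda)$ and in $(-\lambda,0)$ satisfy
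\be\label{eq:AM}
n_\pm(\lambda)=\frac{\sqrt\lambda}{\pi}\Big(\int\sqrt{\omega_\pm(x)}\,dx+o(1)\Big),\quad \lambda\to\infty.
\ee
In general, however, the positive spectrum is not governed by the positive part $\omega_+$. For instance, if $\omega=-1+f'$ with $|f|\le\eps$, then there is no spectrum in $(0,\eps^{-2})$, no matter how large $f'$ is.

The natural framework for such questions is that of canonical systems
\be\label{eq:can0}
JY'=zHY,\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad H=\begin{pmatrix}a&b\\b&c\end{pmatrix}\ge0.
\ee
J.\ Eckhardt, A.\ Kostenko and G.\ Teschl \cite{ekt} described the Hamiltonians $H$ whose Weyl function has constant or regularly varying high-energy asymptotics of a prescribed form, and they applied this to indefinite strings. Later work has dispensed with regularity assumptions. The size of the Weyl function on the imaginary axis was found by M.\ Langer, R.\ Pruckner and H.\ Woracek \cite{lpw} and by J.\ Reiffenstein \cite{reif}. Discreteness of the spectrum was characterized by R.\ Romanov and H.\ Woracek \cite{rw} (see also \cite{ekd,rs2}), and the density of the eigenvalues was determined in \cite{rw} and by M.\ Langer, J.\ Reiffenstein and H.\ Woracek \cite{lrw}. The quantities estimated in these later papers do not change under the reflection $z\mapsto -z$. When the two halves of the spectrum are of different size, they register only the larger one. The same holds for the form boundedness criteria of V.\ G.\ Maz'ya and I.\ E.\ Verbitsky \cite{mv1,mv2}, and for the theorems of D.\ Damanik with R.\ Killip \cite{dk} and with C.\ Remling \cite{dr}, which deal with the potentials $\omega$ and $-\omega$ simultaneously.

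Much less is known about one half of the spectrum alone. The Hamiltonians for which it is empty or finite have been described (see \cite{wi,kww,rs1}). The absence of spectrum in $(0,\lambda)$ is equivalent to the solvability of a Riccati inequality (see \cite[Chapter XI]{hart}, \cite{jmv,mv3}), and there are many oscillation tests which are either necessary or sufficient (see \cite{will}). To the best of our knowledge, no analog of \eqref{eq:KK} has been available for weights of arbitrary sign.

The purpose of this article is to provide this analog, for every eigenvalue and for every canonical system. In the case of \eqref{eq:string} the result reads as follows. Let $\Wr$ be an anti-derivative of $\omega$. For a bounded interval $I$, let $3I$ be the concentric interval of three times the length, and put
\be\label{eq:muintro}
\mu(I)=|I|^{1/2}\,\frac{\displaystyle\inf_{w\text{ non-increasing}}\int_I(\Wr-w)^2dx}{\displaystyle\Big(\inf_{w\text{ constant}}\int_{3I}(\Wr-w)^2dx\Big)^{1/2}}.
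\ee
Let $\mu_k$ be the supremum of $\min_j\mu(I_j)$ over all intervals $I_1,\dots,I_k$ such that $3I_1,\dots,3I_k$ are disjoint subintervals of $(0,\infty)$. Then the $k$-th positive point $\lambda_k$ of the spectrum satisfies
\be\label{eq:mainintro}
\frac14\,\mu_k\le\frac1{\lambda_k}\le K\mu_k,\qquad k\in\N,
\ee
with an absolute constant $K$ (Theorems \ref{th:main} and \ref{th:string}). No assumption is made on the size, sign or regularity of $\omega$, beyond $\Wr\in L^2_{\loc}$. The numerator in \eqref{eq:muintro} measures how far $\omega$ is from being non-positive. The denominator accounts for the damping caused by nearby negative mass. From \eqref{eq:mainintro} and its proof we obtain criteria for one-sided spectral gaps and one-sided discreteness (Corollary \ref{cor:ess}), a characterization of all semibounded canonical systems (Theorem \ref{th:semi}), and a characterization of the weights of arbitrary sign in Hardy's inequality (Theorem \ref{th:hardy}).

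The starting point of the proof, the Riccati equation, is classical. So is the use of a variable length scale, which goes back at least to M.\ Otelbaev \cite{otel} and also underlies \cite{lrw}. The new step is to take this scale from a solution rather than from the coefficients, and to compare the solution of the Riccati equation with local monotone approximations of $\Wr$. The value of $K$ which comes out is large, and we make no attempt to optimize it.

The paper is arranged as follows. Section \ref{sec:can} contains the oscillation theory that we need, the definition of $\mu(I)$ for canonical systems and some examples. The main results are proved in Section \ref{sec:main}. They are applied to generalized indefinite strings and to oscillation theory in Section \ref{sec:str}, and to Hardy's inequality and Schr\"odinger operators in Section \ref{sec:schr}. Appendix \ref{app} recalls how the numerator in \eqref{eq:muintro} is computed from a concave majorant.

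\section{Two-dimensional canonical systems}\label{sec:can}

\subsection{Preliminaries}\label{sec:pre}

We consider \eqref{eq:can0} on an interval $[0,L)$ with $0<L\le\infty$. Written out, the system is
\be\label{eq:can}
Y_1'=z(bY_1+cY_2),\qquad Y_2'=-z(aY_1+bY_2).
\ee
As in \cite{ekt}, a \emph{Hamiltonian} is a real, locally integrable matrix function $H$ such that $H\ge0$ and $H\neq0$ almost everywhere, $\int_0^L\tr\,H\,dt=\infty$, and $c$ does not vanish almost everywhere. We set
\[
C(t)=\int_0^tc(s)\,ds,\qquad \ell=\lim_{t\to L}C(t)\in(0,\infty].
\]
Let $\theta(z,t)$ and $\phi(z,t)$ be the solutions with initial values $(1,0)^\top$ and $(0,1)^\top$. For non-real $z$, the Weyl function $m(z)$ is the unique number for which $\psi=\theta+m\phi$ satisfies $\int_0^L\psi^*H\psi\,dt<\infty$. It is a Herglotz--Nevanlinna function. The support $\sigma$ of the measure in its integral representation is the \emph{spectrum} of the system.

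We use the following standard facts of Weyl theory (see, e.g., \cite[Chapter 3]{rem}). Let $C(t)>0$.
\begin{enumerate}[label=(W\arabic*), leftmargin=*]
\item\label{W1} The function $m_t=-\theta_1(\cdot,t)/\phi_1(\cdot,t)$ is a meromorphic Herglotz--Nevanlinna function whose poles are the zeros of $\phi_1(\cdot,t)$. As $t\to L$, we have $m_t\to m$ locally uniformly on $\C\backslash\R$, and so the corresponding measures converge vaguely.
\item\label{W2} The function $\phi_1(\cdot,t)/\phi_2(\cdot,t)$ is a non-constant Herglotz--Nevanlinna function. The function $\psi_2(\cdot,t)/\psi_1(\cdot,t)$ is a Herglotz--Nevanlinna function or identically infinite.
\end{enumerate}

For $\lambda>0$ let $n_+(\lambda)$ and $n_-(\lambda)$ be the numbers, possibly infinite, of points of $\sigma$ in $(0,\lambda)$ and in $(-\lambda,0)$. Put
\be\label{eq:lamk}
\lambda_k^\pm=\inf\{\lambda>0\,|\,n_\pm(\lambda)\ge k\}\in[0,\infty],\qquad k\in\N.
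\ee
Thus $\lambda_1^+,\lambda_2^+,\dots$ are the positive eigenvalues below the first accumulation point of $\sigma\cap(0,\infty)$. If there are only finitely many of them, then the remaining $\lambda_k^+$ equal this point, or $\infty$ if there is no such point. Replacing $b$ by $-b$ turns $m(z)$ into $-m(-z)$ and so reflects the spectrum. It therefore suffices to study the positive half.

It is convenient to measure length by the variable $x=C(t)$. For an open interval $I\subseteq(0,\ell)$ we write
\[
I^\sharp=\{t\in[0,L)\,|\,C(t)\in I\},
\]
which is an open interval with $\int_{I^\sharp}c\,dt=|I|$. On an interval where $C$ is constant we have $b=c=0$ almost everywhere, and hence $Y_1$ is constant there for each solution $Y$. So $Y_1$ may be regarded as a continuous function of $x$, and its zeros will always be counted in this variable. For $\lambda>0$ and $0<x\le\ell$, let $N(\lambda,x)$ be the number of zeros of $\phi_1(\lambda,\cdot)$ in $(0,x)$.

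The next lemma is a form of the oscillation theorem (compare \cite{rs1}). We include a proof which also covers all degenerate cases.

\begin{lemma}\label{lem:osc}
The number $N(\lambda,x)$ is non-decreasing in $\lambda$ and finite for $x<\ell$. Moreover:
\begin{enumerate}[label=\emph{(\roman*)}, ref=(\roman*), leftmargin=*, widest=ii]
\item\label{osc1} We have $n_+(\lambda)=N(\lambda,\ell)$ for all $\lambda>0$.
\item\label{osc2} The spectrum is bounded from above if and only if there are $\lambda>0$ and $M\in\N$ such that $N(\lambda',x)\le N(\lambda,x)+M$ for all $\lambda'>\lambda$ and $0<x\le\ell$. In this case one can take $M=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write a non-trivial real solution for $z\in\R$ as $Y=R(\sin\gamma,\cos\gamma)^\top$ with $R>0$ and a continuous Pr\"ufer angle $\gamma$. Then $\gamma'=z\,Y^\top HY/R^2$. Let $\vartheta(z,t)$ be the angle of $\phi$ with $\vartheta(z,0)=0$.

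For $\lambda>0$ the function $\vartheta(\lambda,\cdot)$ is non-decreasing. If it equals $k\pi$ on an interval, then $\lambda c=\vartheta'=0$ almost everywhere there. Hence the non-empty sets $\{\vartheta(\lambda,\cdot)=k\pi\}$ are exactly those level sets of $C$ on which $\phi_1$ vanishes. For $C(t)>0$ this gives
\be\label{eq:Ntheta}
N(\lambda,C(t))=\#\{k\in\N\,|\,k\pi<\vartheta(\lambda,t)\}.
\ee
By \ref{W2}, the function $\vartheta(\cdot,t)$ is strictly increasing, and $\vartheta(0,t)=0$. So \eqref{eq:Ntheta} is also the number of poles of $m_t$ in $(0,\lambda)$. This proves the first sentence of the lemma, and \ref{W1} yields $n_+(\lambda)\le N(\lambda,\ell)$. In the same way, if the inequality in \ref{osc2} holds, then each $m_t$ has at most $M$ poles in $(\lambda,\infty)$. Then $\sigma\cap(\lambda,\infty)$ has at most $M$ points and is bounded.

For the converse statements, let $\Delta$ be an open interval containing only finitely many points of $\sigma$. Then $m$ is meromorphic and real on $\Delta$, and these points are its poles. Choose a continuous function $\alpha(z,0)$ on $\Delta$ with $\cot\alpha(z,0)=m(z)$, and let $\alpha(z,t)$ be the Pr\"ufer angle with this initial value. Since $\cot\alpha=\psi_2/\psi_1$, the function $\alpha(\cdot,t)$ is non-increasing by \ref{W2}. If $z$ is not a pole, then $\phi$ and $\psi$ are linearly independent, so that $\vartheta(z,t)-\alpha(z,t)\notin\pi\Z$ for all $t$.

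Suppose that $n=n_+(\lambda)$ is finite. Take $\Delta=(0,\lambda)$, with $\alpha(z,0)\in(0,\pi)$ for small $z$. Then $\alpha(z,0)>-n\pi$ on $\Delta$. Therefore $\vartheta(z,t)-\alpha(z,t)<n\pi$ for all $t$ whenever $z$ is not a pole. Moreover, $\alpha(z,t)\le\alpha(0+,t)=\alpha(0+,0)\le\pi$. It follows that $\vartheta(\lambda,t)\le(n+1)\pi$, and \eqref{eq:Ntheta} gives $N(\lambda,\ell)\le n$.

Finally, suppose that $\Delta=(\lambda_0,\infty)$, with $\lambda_0>0$, does not meet $\sigma$, and take $\alpha(z,0)\in(0,\pi)$. Then $-\pi<\vartheta-\alpha<0$ for all $t$. For $\lambda'>\lambda>\lambda_0$ we get
\[
\vartheta(\lambda',t)<\alpha(\lambda',t)\le\alpha(\lambda,t)<\vartheta(\lambda,t)+\pi,
\]
which is the inequality in \ref{osc2} with $M=1$.
\end{proof}

\subsection{The local quantities}\label{sec:mu}

For real numbers or functions $v$ and $w$ put
\[
h_{v,w}=a+b(v+w)+cvw,\qquad h_w=h_{w,w}=a+2bw+cw^2.
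\]
These are the values of the non-negative form $H$ on the vectors $(1,v)^\top$ and $(1,w)^\top$. The Cauchy--Schwarz and triangle inequalities for this form give
\be\label{eq:CS}
|h_{v,w}|\le\sqrt{h_vh_w},\quad |b+cw|\le\sqrt{c\,h_w},\quad
\big|\sqrt{h_v}-\sqrt{h_w}\big|\le\sqrt c\,|v-w|\le\sqrt{h_v}+\sqrt{h_w}.
\ee
If $Y$ is a real solution for $z=\lambda$ and $Y_1\ne0$ on some interval, then $v=Y_2/Y_1$ satisfies
\be\label{eq:ric}
v'=-\lambda h_v,\qquad (\log|Y_1|)'=\lambda(b+cv)
\ee
there. In particular, $v$ is non-increasing if $\lambda>0$.

For a bounded open interval $I$, let $nI$ be the concentric open interval of length $n|I|$. We call $I$ \emph{admissible} if the closure of $3I$ is contained in $(0,\ell)$.

\begin{definition}\label{def:mu}
For an open interval $I$ with compact closure in $(0,\ell)$ let
\be\label{eq:VD}
V(I)=\min_{w\in\R}\int_{I^\sharp}h_w\,dt=\frac1{|I|}\det\int_{I^\sharp}H\,dt,\qquad
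D_\pm(I)=\inf_w\int_{I^\sharp}h_w\,dt,
\ee
where the infimum is taken over all bounded functions $w$ on $I^\sharp$ which are non-increasing for $D_+$ and non-decreasing for $D_-$. For admissible $I$ set
\be\label{eq:mu}
\mu_\pm(I)=D_\pm(I)\sqrt{\frac{|I|}{V(3I)}},
\ee
with $\mu_\pm(I)=0$ if $V(3I)=0$. Finally, put
\be\label{eq:muk}
\mu_k^\pm=\sup\,\min_{1\le j\le k}\mu_\pm(I_j),\qquad k\in\N,
\ee
where the supremum is taken over all admissible $I_1,\dots,I_k$ such that $3I_1,\dots,3I_k$ are pairwise disjoint.
\end{definition}

Replacing $b$ by $-b$ interchanges $D_+$ and $D_-$ and leaves $V$ unchanged. Since $D_\pm(I)\le V(I)\le V(3I)$, we have
\be\label{eq:mutriv}
\mu_\pm(I)\le\sqrt{|I|\,D_\pm(I)}.
\ee

These quantities are easy to express in the variable $x$. Because $H\ge0$, the images on $(0,\ell)$ of the measures $c\,dt$, $b\,dt$ and $a\,dt$ under $C$ have the form
\be\label{eq:images}
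dx,\qquad -\Wr\,dx,\qquad \Wr^2dx+d\dip,
\ee
with a real function $\Wr\in L^2_{\loc}$ and a non-negative measure $\dip$. A monotone function of $t$ agrees with a monotone function of $C(t)$ outside the intervals on which $C$ is constant, and on those intervals $h_w=a$. Consequently,
\be\label{eq:VDstring}
V(I)=\dip(I)+\min_{w\in\R}\int_I(\Wr-w)^2dx,\qquad D_\pm(I)=\dip(I)+\inf_w\int_I(\Wr-w)^2dx,
\ee
where $w$ in the infimum is now a monotone function of $x$. This infimum is evaluated in Lemma \ref{lem:iso}.

\subsection{Examples}\label{sec:ex}

\begin{example}
Let $\ell<\infty$, and let $H$ be the identity matrix on $[0,\ell)$ and $\bigl(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\bigr)$ on $[\ell,\infty)$. Then $m(z)=-\cot(\ell z)$ and $D_\pm(I)=V(I)=|I|$. Hence
\[
\frac1{\lambda_k^\pm}=\frac{\ell}{\pi k},\qquad \mu_k^\pm=\frac{\ell}{3\sqrt3\,k}.
\]
\end{example}

\begin{example}
For $\eps>0$ let
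\[
H(t)=\begin{pmatrix}t^2+\eps^2&t\\t&1\end{pmatrix},\quad t\in[0,\infty),
\]
so that $\Wr(x)=-x$ and $d\dip=\eps^2dx$. Here $-Y_1''=(\eps^2z^2-z)Y_1$, and thus $\lambda_k^+=\eps^{-2}$ and $\lambda_k^-=0$ for all $k$. We have $D_+(I)=\eps^2|I|$ and $D_-(I)=V(I)=|I|^3/12+\eps^2|I|$. Therefore
\[
\mu_+(I)=\frac{\eps^2|I|}{\sqrt{\frac94|I|^2+3\eps^2}},\qquad \mu_k^+=\frac23\,\eps^2,\qquad\mu_k^-=\infty.
\]
Both $|I|\,D_+(I)$ and $|I|\,V(I)$ are unbounded. The gap becomes visible only in the quotient \eqref{eq:mu}.
\end{example}

\begin{example}
Let $\dip=0$ and $\Wr(x)=-x+f(x)$ with a measurable function $|f|\le\eps$. This is the weight $-1+f'$ from the introduction. Then $D_+(I)\le\eps^2|I|$. If $|I|\ge4\eps$, then $V(3I)\ge|I|^3$ and so $\mu_+(I)\le\eps^2$. If $|I|<4\eps$, then \eqref{eq:mutriv} gives $\mu_+(I)\le4\eps^2$. Hence $\mu_1^+\le4\eps^2$.
\end{example}

\section{One-sided estimates for canonical systems}\label{sec:main}

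The following theorem is our main result.

\begin{theorem}\label{th:main}
There is an absolute constant $K$ such that for every Hamiltonian $H$ and every $k\in\N$,
\be\label{eq:main}
\frac14\,\mu_k^+\le\frac1{\lambda_k^+}\le K\mu_k^+,\qquad \frac14\,\mu_k^-\le\frac1{\lambda_k^-}\le K\mu_k^-.
\ee
The values $0$ and $\infty$ are allowed in these inequalities.
\end{theorem}

By Lemma \ref{lem:osc}, we have to relate $\mu_+$ to the zeros of solutions. This is done in the next two subsections.

\subsection{Intervals without zeros}

\begin{proposition}\label{prop:low}
Let $\lambda>0$ and let $I$ be admissible. If there is a real solution $Y$ for $z=\lambda$ such that $Y_1$ has no zero in $3I$, then $\mu_+(I)\le4/\lambda$.
\end{proposition}

\begin{proof}
We may assume that $s=\sqrt{V(3I)/|I|}$ is positive, so that $\mu_+(I)=D_+(I)/s$. The function $v=Y_2/Y_1$ is non-increasing on $(3I)^\sharp$, which contains the closure of $I^\sharp=(t_0,t_1)$. By \eqref{eq:ric},
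\be\label{eq:low1}
D_+(I)\le\int_{t_0}^{t_1}h_v\,dt=\frac{v(t_0)-v(t_1)}\lambda.
\ee
Let $w\in\R$ be the constant which realizes the minimum in $V(3I)$. We claim that
\be\label{eq:low2}
v(t_0)-w\le\max\Big(2s,\frac4{\lambda|I|}\Big),\qquad w-v(t_1)\le\max\Big(2s,\frac4{\lambda|I|}\Big).
\ee
Suppose that $p=v(t_0)-w>2s$, and let $I_0$ be the left third of $3I$. On $I_0^\sharp$ we have $u=v-w\ge p$ and $\lambda h_v/u^2=(1/u)'$. Divide the inequality $\sqrt c\,u\le\sqrt{h_v}+\sqrt{h_w}$ by $u$ and take norms in $L^2(I_0^\sharp)$. This gives
\[
\sqrt{|I|}\le\frac1{\sqrt{\lambda p}}+\frac{\sqrt{V(3I)}}p\le\frac1{\sqrt{\lambda p}}+\frac{\sqrt{|I|}}2,
\]
that is, $p\le4/(\lambda|I|)$. The second inequality in \eqref{eq:low2} follows in the same way from the right third of $3I$.

By \eqref{eq:low1} and \eqref{eq:low2}, either $D_+(I)\le4s/\lambda$ or $D_+(I)\le8/(\lambda^2|I|)$. In the first case we are done. In the second case \eqref{eq:mutriv} yields $\mu_+(I)\le\sqrt8/\lambda$.
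\end{proof}

\subsection{Nodal intervals}

\begin{proposition}\label{prop:up}
There is an absolute constant $K$ with the following property. Let $Y$ be a real solution for $z=\lambda>0$, and let $X=(x_-,x_+)$ with $0\le x_-<x_+<\ell$. If $Y_1$ vanishes at $x_-$ and $x_+$ but nowhere in $X$, then there is an interval $I$ with
\[
9I\subseteq X\quad\text{and}\quad\mu_+(I)\ge\frac1{K\lambda}.
\]
\end{proposition}

\begin{proof}
Replacing $H$ by $\lambda H$ multiplies $C$, $V$, $D_+$ and $\mu_+$ by $\lambda$, so we may assume that $\lambda=1$. We may also assume that $y=Y_1$ is positive on $X^\sharp=(\tau_-,\tau_+)$. Put $v=Y_2/Y_1$. By \eqref{eq:CS} and \eqref{eq:ric},
\be\label{eq:harnack}
\Big|\log\frac{y(t')}{y(t)}\Big|^2\le\Phi(t,t'):=\big(C(t')-C(t)\big)\int_t^{t'}h_v,\qquad \tau_-<t\le t'<\tau_+.
\ee
The number
\[
\cE=\int_{\tau_-}^{\tau_+}y^2h_v\,dt=\int_{\tau_-}^{\tau_+}Y^\top HY\,dt
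\]
is finite because $\tau_+<L$. It is positive by \eqref{eq:harnack}, since $y$ is not constant. We shall bound $\cE$ by a multiple of itself. The symbols $\lesssim$ and $\asymp$ refer to absolute constants.

\smallskip
\emph{Step 1: A length scale.} We construct a positive function $r$ on $X$ with Lipschitz constant at most one such that, for all $x\in X$,
\be\label{eq:r1}
B_x:=\Big(x-\frac{r(x)}3,\,x+\frac{r(x)}3\Big)\subseteq X,\qquad\int_{B_x^\sharp}h_v\,dt\le\frac3{r(x)},
\ee
and such that
\be\label{eq:r2}
\int_X\frac{y(x)^2}{r(x)^2}\,dx\lesssim\cE.
\ee

The function $\Phi$ is continuous and vanishes on the diagonal. By \eqref{eq:harnack}, it tends to infinity when one argument is fixed and the other tends to $\tau_\pm$. Hence there is an increasing sequence $(t_k)_{k\in\Z}$ with $\Phi(t_k,t_{k+1})=1$, and it tends to $\tau_\pm$ as $k\to\pm\infty$. Put $x_k=C(t_k)$, $d_k=x_{k+1}-x_k>0$ and $\delta_k=\min(d_{k-1},d_k)$. Then $\int_{t_k}^{t_{k+1}}h_v\,dt=1/d_k$. Define
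\[
r(x)=\min(\delta_k+x-x_k,\ \delta_{k+1}+x_{k+1}-x),\qquad x_k\le x\le x_{k+1}.
\]
Since $r(x_k)=\delta_k$ from either side, $r$ is well defined and has the required Lipschitz bound.

To check \eqref{eq:r1}, let $x_k$ be a node nearest to $x$. By symmetry we may assume that $x=x_k+\eta$ with $0\le\eta\le d_k/2$. Then $r(x)\le\delta_k+\eta\le3d_k/2$, and so
\[
B_x\subseteq\Big(x_k+\frac{2\eta-\delta_k}3,\ x_{k+1}\Big).
\]
If $\eta\ge\delta_k/2$, then $B_x^\sharp\subseteq(t_k,t_{k+1})$, and the integral in \eqref{eq:r1} is at most $1/d_k\le3/(2r(x))$. Otherwise $B_x^\sharp\subseteq(t_{k-1},t_{k+1})$ and $r(x)\le3\delta_k/2$, so the integral is at most $2/\delta_k\le3/r(x)$.

To check \eqref{eq:r2}, note that by \eqref{eq:harnack} the values of $y$ on $[t_k,t_{k+1}]$ differ by a factor of at most $\E$. Hence $y(x_k)\asymp y(x_{k+1})$ and $\cE\asymp\sum_ky(x_k)^2/d_k$. Since
\[
\int_{x_k}^{x_{k+1}}\frac{dx}{r(x)^2}\le\frac1{\delta_k}+\frac1{\delta_{k+1}}\le\frac1{d_{k-1}}+\frac2{d_k}+\frac1{d_{k+1}},
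\]
summation over $k$ gives \eqref{eq:r2}.

\smallskip
\emph{Step 2: A partition of unity.} By \eqref{eq:r1} we have $r(x)\le3\dist(x,\partial X)$. Therefore $S(x)=30\int_{x_0}^xd\xi/r(\xi)$ maps $X$ onto $\R$. For $j\in\Z$ put
\[
\xi_j=S^{-1}(j),\quad I_j=(\xi_{j-1},\xi_{j+1}),\quad\chi_j=\max(0,1-|S-j|),
\]
and write $r_j=r(\xi_j)$, $y_j=y(\xi_j)$. Then $\sum_j\chi_j=1$ on $X$.

As $|(\log r)'|\le1/r$, we have $|\log(r/r_j)|\le1/30$ on $I_j$. So both $\xi_j-\xi_{j-1}$ and $\xi_{j+1}-\xi_j$ lie between $\E^{-1/30}r_j/30$ and $\E^{1/30}r_j/30$. Because $9\,\E^{1/30}/30<1/3$, it follows that $9I_j\subseteq B_{\xi_j}\subseteq X$. Together with \eqref{eq:harnack} and \eqref{eq:r1}, this shows that
\be\label{eq:Ij}
|I_j|\asymp r_j,\qquad|\chi_j'|\lesssim\frac1{r_j},\qquad\int_{(3I_j)^\sharp}h_v\,dt\le\frac3{r_j},\qquad y\asymp y_j\ \text{ on }I_j.
\ee
Each point of $X$ lies in at most two of the intervals $I_j$, so \eqref{eq:r2} implies
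\be\label{eq:sum}
\sum_j\frac{y_j^2}{r_j}\lesssim\cE.
\ee

Let $w$ be any value taken by $v$ on $(3I_j)^\sharp$. By \eqref{eq:ric} and \eqref{eq:Ij} we have $|v-w|\le3/r_j$ on this interval. The inequality $h_w\le2h_v+2c(v-w)^2$ then gives $V(3I_j)\lesssim1/r_j$.

Set $\mu=\sup_j\mu_+(I_j)$. It suffices to prove that $\mu\gtrsim1$, so we may assume that $\mu$ is finite. By \eqref{eq:mu} we have $D_+(I_j)\lesssim\mu/r_j$. Given $\eps>0$, we can thus choose bounded non-increasing functions $w_j$ on $I_j^\sharp$ with
\be\label{eq:wj}
\int_{I_j^\sharp}h_{w_j}\,dt\lesssim\frac{\mu+\eps}{r_j}.
\ee

\smallskip
\emph{Step 3: The energy estimate.} From now on, $\chi_j$ and $\chi_j'$ are evaluated at $C(t)$, and all integrals are taken over $I_j^\sharp$ with respect to $t$. The values of $\chi_j'$ at its finitely many discontinuities do not matter, since $b=c=0$ almost everywhere on each level set of $C$. The function $f_j=\chi_jy^2$ is non-negative and absolutely continuous, and it vanishes at both ends of $I_j^\sharp$. By \eqref{eq:ric},
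\[
f_j'=c\,\chi_j'y^2+2f_j\,(b+cv).
\]
Integration by parts gives $\int vf_j'=\int f_jh_v$. It also gives $\int w_jf_j'\ge0$, because $w_j$ is non-increasing. Hence
\[
\int f_jh_v\ge\int(v-w_j)f_j'=\int c(v-w_j)\chi_j'y^2+2\int f_j(v-w_j)(b+cv).
\]
Now insert the identities
\[
c(v-w_j)=(b+cv)-(b+cw_j),\qquad(v-w_j)(b+cv)=h_v-h_{v,w_j}.
\]
After rearranging we arrive at
\be\label{eq:key}
\int\chi_jy^2h_v+\int\chi_j'y^2(b+cv)\le2\int\chi_jy^2h_{v,w_j}+\int\chi_j'y^2(b+cw_j).
\ee
By \eqref{eq:CS}, \eqref{eq:Ij} and \eqref{eq:wj}, the right-hand side is
\[
\lesssim y_j^2\bigg[\Big(\int h_v\Big)^{1/2}+\frac{|I_j|^{1/2}}{r_j}\bigg]\Big(\int h_{w_j}\Big)^{1/2}\lesssim\sqrt{\mu+\eps}\ \frac{y_j^2}{r_j}.
\]
In the same way, $\int|\chi_j'y^2(b+cv)|\lesssim y_j^2/r_j$, which is summable by \eqref{eq:sum}. We may therefore sum \eqref{eq:key} over $j$ under the integral sign. Since $\sum_j\chi_j=1$ and $\sum_j\chi_j'=0$, the left-hand sides add up to $\cE$. Using \eqref{eq:sum} once more, we obtain
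\[
\cE\lesssim\sqrt{\mu+\eps}\ \cE.
\]
As $0<\cE<\infty$ and $\eps$ is arbitrary, it follows that $\mu\gtrsim1$.
\end{proof}

For the rest of the paper, $K$ denotes the constant from Proposition \ref{prop:up}.

\subsection{The spectrum on one half-line}

\begin{proof}[Proof of Theorem \ref{th:main}]
By reflection it suffices to treat the plus sign. Let $\lambda>0$.

If $\mu_k^+>4/\lambda$, then there are $k$ admissible intervals $I_j$ with disjoint triples and $\mu_+(I_j)>4/\lambda$. By Proposition \ref{prop:low}, the function $\phi_1(\lambda,\cdot)$ has a zero in each $3I_j$. Lemma \ref{lem:osc} gives $n_+(\lambda)\ge k$, that is, $\lambda_k^+\le\lambda$. This proves the lower bound.

If $\lambda>\lambda_k^+$, then $N(\lambda,\ell)=n_+(\lambda)\ge k$. Let $0=z_0<z_1<\dots<z_k<\ell$ be the first zeros of $\phi_1(\lambda,\cdot)$. Applying Proposition \ref{prop:up} to each interval $(z_{j-1},z_j)$, we get $\mu_k^+\ge1/(K\lambda)$. This proves the upper bound.
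\end{proof}

Let $\lambda_\infty^\pm=\lim_{k\to\infty}\lambda_k^\pm$. Thus $\lambda_\infty^+$ is the smallest accumulation point of $\sigma\cap(0,\infty)$, or $\infty$ if there is none. Put
\be\label{eq:muinf}
\mu_\infty^\pm=\lim_{x\to\ell}\,\sup\{\mu_\pm(I)\,|\,I\text{ admissible},\ 3I\subseteq(x,\ell)\}.
\ee

\begin{corollary}\label{cor:ess}
The inequalities \eqref{eq:main} hold for $k=\infty$ as well. Moreover:
\begin{enumerate}[label=\emph{(\roman*)}, ref=(\roman*), leftmargin=*, widest=iii]
\item There is a $\delta>0$ with $\sigma\cap(0,\delta)=\emptyset$ if and only if $\sup_I\mu_+(I)<\infty$.
\item The set $\sigma\cap(0,\lambda)$ is finite for all $\lambda>0$ if and only if $\mu_\infty^+=0$.
\item For each $p>0$, the series $\sum_k(\lambda_k^+)^{-p}$ converges if and only if $\sum_k(\mu_k^+)^p$ does.
\end{enumerate}
The analogous statements hold for the negative spectrum.
\end{corollary}

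\begin{proof}
We only have to show that $\mu_k^+\to\mu_\infty^+$. If $s<\mu_\infty^+$, then we can successively choose infinitely many admissible intervals with disjoint triples and $\mu_+(I)>s$. Hence $\mu_k^+\ge s$ for all $k$.

If $s>\mu_\infty^+$, then there is an $x=C(t)\in(0,\ell)$ such that $\mu_+(I)>s$ implies $x\in3I$ or $3I\subseteq(0,x)$. In the latter case \eqref{eq:mutriv} gives $s^2<|I|\int_0^ta$, so that $|I|$ is bounded from below. Hence the number of such intervals with disjoint triples is bounded, and $\mu_k^+\le s$ for large $k$.
\end{proof}

\begin{remark}
Criteria for the discreteness and for the summability of the whole spectrum are due to \cite{rw,lrw}, and the distance from zero to the whole essential spectrum was estimated in \cite{rs2}. These results concern the absolute values of the spectral points. Theorem \ref{th:main} distinguishes their signs, and it applies to each of them individually.
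\end{remark}

\subsection{Semibounded canonical systems}

Let $P$ be the set of all $x\in(0,\ell)$ such that $D_+(I)>0$ for every admissible interval $I$ containing $x$. By \eqref{eq:VDstring} and Lemma \ref{lem:iso}, a point lies outside $P$ precisely when it has a neighborhood on which $\dip$ vanishes and $\Wr$ agrees almost everywhere with a non-increasing function. Since monotonicity is a local property, an admissible interval $I$ satisfies
\be\label{eq:P}
\mu_+(I)>0\quad\Longleftrightarrow\quad I\cap P\neq\emptyset.
\ee

\begin{theorem}\label{th:semi}
The number of positive points of the spectrum equals the number of points of $P$. If this number is infinite, then the following conditions are equivalent:
\begin{enumerate}[label=\emph{(\roman*)}, ref=(\roman*), leftmargin=*, widest=ii]
\item\label{semi1} The spectrum is bounded from above.
\item\label{semi2} The set $P$ is a sequence $p_1<p_2<\cdots$ which tends to $\ell$, and with the midpoints $q_j=(p_j+p_{j+1})/2$ we have
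\be\label{eq:semi}
\liminf_{j\to\infty}\ \sup\{\mu_+(I)\,|\,3I\subseteq(q_{j-1},q_j)\}>0.
\ee
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{prop:up} and \eqref{eq:P}, there is a point of $P$ strictly between any two consecutive zeros of $\phi_1(\lambda,\cdot)$. Conversely, any $k$ points of $P\cap(0,x)$ lie in admissible intervals whose triples are disjoint subsets of $(0,x)$. By \eqref{eq:P} and Proposition \ref{prop:low}, each triple contains a zero of $\phi_1(\lambda,\cdot)$ when $\lambda$ is large. Therefore
\be\label{eq:supN}
\sup_{\lambda>0}N(\lambda,x)=\#\big(P\cap(0,x)\big),\qquad0<x\le\ell.
\ee
For $x=\ell$ this is the first claim. Now let $P$ be infinite.

\ref{semi1} $\Rightarrow$ \ref{semi2}. By Lemma \ref{lem:osc} and \eqref{eq:supN}, there is a $\lambda>0$ with
\[
\#\big(P\cap(0,x)\big)\le N(\lambda,x)+1,\qquad0<x\le\ell.
\]
Hence $P$ is a sequence which increases to $\ell$, and the same is true of the zeros $0=z_0<z_1<\cdots$ of $\phi_1(\lambda,\cdot)$. The interval $(0,z_i]$ contains at most $i+1$ points of $P$, and each of its $i$ nodal intervals contains at least one. So, for all large $j$, the point $p_j$ lies in a nodal interval $X$ which contains no other point of $P$.

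Proposition \ref{prop:up} provides an interval $I$ with $9I\subseteq X\subseteq(p_{j-1},p_{j+1})$ and $\mu_+(I)\ge1/(K\lambda)$. By \eqref{eq:P} it contains $p_j$. Then $|p_{j\pm1}-p_j|\ge4|I|$, and thus $3I\subseteq(q_{j-1},q_j)$. This proves \eqref{eq:semi}.

\ref{semi2} $\Rightarrow$ \ref{semi1}. By \eqref{eq:semi} and Proposition \ref{prop:low}, there are $\lambda>0$ and $j_0$ such that $\phi_1(\lambda,\cdot)$ has a zero in $(q_{j-1},q_j)$ for every $j\ge j_0$. Each of these intervals contains exactly one point of $P$. Hence $\#(P\cap(0,x))\le N(\lambda,x)+j_0$ for all $x$. In view of \eqref{eq:supN}, Lemma \ref{lem:osc} shows that the spectrum is bounded from above.
\end{proof}

\begin{remark}
The first claim of Theorem \ref{th:semi} is known in a different notation (see \cite{kww,rs1}). So is the fact that semiboundedness forces $\Wr$ to be piecewise monotone (see \cite{wi}). The new point is that \eqref{eq:semi} is exactly the additional condition needed. Boundedness from below is characterized in the same way, with $D_-$ and $\mu_-$.
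\end{remark}

\subsection{General systems and other energies}

Consider $JY'+QY=zHY$, where $Q$ is real, symmetric and locally integrable. Assume that the limit-point case prevails at $L$ and that the Weyl function $m$ is not identically infinite. Let $U(z,\cdot)$ be the fundamental matrix with $U(z,0)=I_2$. For $E\in\R$, the substitution $Y=U(E,\cdot)\tilde Y$ leads to the canonical system with the Hamiltonian
\[
H_E=U(E,\cdot)^\top H\,U(E,\cdot),
\]
whose Weyl function is $m(E+\cdot)$ (see \cite[Section 3.4]{ekt}). Applying Theorem \ref{th:main} to $H_E$ gives the following.

\begin{corollary}
For every $E\in\R$ and $k\in\N$, the distance from $E$ to the $k$-th point of the spectrum to the right of $E$, understood as in \eqref{eq:lamk}, lies between $1/(K\mu_k^+)$ and $4/\mu_k^+$, where $\mu_k^+$ is formed from $H_E$. The same holds to the left of $E$ with $\mu_k^-$.
\end{corollary}

Thus the solutions at the single energy $E$ locate the spectrum on either side of $E$. This applies in particular to Dirac and Sturm--Liouville operators.

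\section{One-sided estimates for generalized indefinite strings}\label{sec:str}

A generalized indefinite string \cite{ek} is a spectral problem
\be\label{eq:gis}
-y''=z\,y\,\omega+z^2y\,\dip
\ee
on an interval $[0,\ell)$, where $\omega\in H^{-1}_{\loc}([0,\ell))$ is real and $\dip$ is a non-negative Borel measure. Let $\Wr\in L^2_{\loc}([0,\ell))$ be the normalized anti-derivative of $\omega$. Let $\mathrm x$ be the generalized inverse of
\[
x\mapsto x+\int_0^x\Wr(\xi)^2d\xi+\dip([0,x)).
\]
By \cite[Section 6]{ek} (see also \cite[Section 6]{ekt}), followed by a change of the sign of $b$, the Weyl function of \eqref{eq:gis} coincides with that of the Hamiltonian
\be\label{eq:Hstring}
H=\begin{pmatrix}1-\mathrm x'&-\mathrm x'\,\Wr\circ\mathrm x\\-\mathrm x'\,\Wr\circ\mathrm x&\mathrm x'\end{pmatrix}
\ee
on $[0,\infty)$. Away from zero, the spectrum of the string is the support of the measure of this function. We define $\lambda_k^\pm$ by \eqref{eq:lamk}.

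\begin{theorem}\label{th:string}
For a generalized indefinite string, let $V$ and $D_\pm$ be given by \eqref{eq:VDstring}, and let $\mu_k^\pm$ be given by \eqref{eq:mu}, \eqref{eq:muk} and \eqref{eq:muinf}. Then
\[
\frac14\,\mu_k^\pm\le\frac1{\lambda_k^\pm}\le K\mu_k^\pm,\qquad k\in\N\cup\{\infty\}.
\]
The criteria of Corollary \ref{cor:ess} and Theorem \ref{th:semi} hold as well.
\end{theorem}

\begin{proof}
For the Hamiltonian \eqref{eq:Hstring} we have $C=\mathrm x$, and the images \eqref{eq:images} are formed with the given $\Wr$ and $\dip$. So the results of Section \ref{sec:main} apply.
\end{proof}

For $\dip=0$ this is \eqref{eq:mainintro}. In that case there is a simpler reduction, which we use from now on. A function $u$ solves $-u''=\lambda\,u\,\omega$ with $\lambda\ne0$ if and only if
\be\label{eq:simple}
Y=\begin{pmatrix}u\\\lambda^{-1}u'+\Wr u\end{pmatrix}\quad\text{solves \eqref{eq:can} for $z=\lambda$ and}\quad H=\begin{pmatrix}\Wr^2&-\Wr\\-\Wr&1\end{pmatrix}.
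\ee
Here $C(t)=t$, and $\mu_+(I)$ is the quantity \eqref{eq:muintro}.

Recall that the equation
\be\label{eq:osc}
u''+\lambda q(x)u=0,\qquad x\in[0,\infty),
\ee
is called oscillatory if its real solutions have infinitely many zeros. Following \cite{neh}, it is called strongly oscillatory if it is oscillatory for all $\lambda>0$, and strongly non-oscillatory if it is oscillatory for no $\lambda>0$.

\begin{corollary}\label{cor:nehari}
Let $q\in L^1_{\loc}([0,\infty))$ be real-valued, and let $\mu_\infty^+$ be formed from $\Wr(x)=\int_0^xq$. For $\lambda>0$, equation \eqref{eq:osc} is oscillatory if $\lambda\mu_\infty^+>4$ and non-oscillatory if $\lambda\mu_\infty^+<1/K$. In particular, it is strongly oscillatory if and only if $\mu_\infty^+=\infty$, and strongly non-oscillatory if and only if $\mu_\infty^+=0$.
\end{corollary}

\begin{proof}
By \eqref{eq:simple}, Lemma \ref{lem:osc} and Sturm's separation theorem, \eqref{eq:osc} is oscillatory precisely when $n_+(\lambda)=\infty$. This holds for $\lambda>\lambda_\infty^+$ and fails for $\lambda<\lambda_\infty^+$. Now use Corollary \ref{cor:ess}.
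\end{proof}

\begin{remark}
For $q\ge0$, the corresponding criteria in terms of $\limsup_{x\to\infty}x\int_x^\infty q$ are due to E.\ Hille \cite{hille} and Z.\ Nehari \cite{neh}. Corollary \ref{cor:nehari} requires neither a sign condition nor the convergence of this integral.
\end{remark}

\section{One-sided estimates for Schr\"odinger operators}\label{sec:schr}

In this section, $X\subseteq\R$ is any open interval and $\omega=\Wr'$ with a real function $\Wr\in L^2_{\loc}(X)$. This includes all real Radon measures. All test functions are real, and for $u\in H^1_{\mathrm c}(X)$ we have $\omega(u^2)=-2\int\Wr uu'dx$. An interval $I$ is now called admissible if the closure of $3I$ lies in $X$, and $\mu_+(I)$ is given by \eqref{eq:muintro}. Propositions \ref{prop:low} and \ref{prop:up} involve only a compact part of $X$, so they apply here through \eqref{eq:simple} and a translation.

\subsection{Hardy's inequality with a weight of arbitrary sign}

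For $\kappa\ge0$, let $\beta(\kappa)\in[0,\infty]$ be the smallest constant such that
\be\label{eq:hardy}
\omega(u^2)\le\beta(\kappa)\int_X\big(u'^2+\kappa^2u^2\big)dx,\qquad u\in H^1_{\mathrm c}(X).
\ee
Note that there is no absolute value on the left-hand side. Put
\[
\mu^*(\kappa)=\sup\{\mu_+(I)\,|\,I\text{ admissible},\ \kappa|I|\le1\}.
\]

\begin{theorem}\label{th:hardy}
We have $\frac14\mu^*(0)\le\beta(0)\le K\mu^*(0)$ and
\[
\frac18\,\mu^*(\kappa)\le\beta(\kappa)\le3K\mu^*(\kappa),\qquad\kappa>0.
\]
In particular, \eqref{eq:hardy} holds with a finite constant if and only if $\mu^*(\kappa)<\infty$.
\end{theorem}

\begin{proof}
Let $\kappa|I|\le1$ and $\mu_+(I)>4/\lambda$ with $\lambda>0$. Take a non-trivial real solution of $-u''=\lambda u\omega$ which vanishes at the left endpoint of $3I$. By Proposition \ref{prop:low} it has a zero in $3I$. Restrict it to the interval between these two zeros and extend it by zero. For the solution $Y$ in \eqref{eq:simple} we have $\lambda(Y_1Y_2)'=u'^2+2\lambda\Wr uu'$. Together with Poincar\'e's inequality, this shows that the resulting function $u\in H^1_0(3I)$ satisfies
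\be\label{eq:test}
\lambda\,\omega(u^2)=\int u'^2dx>0,\qquad\kappa^2\int u^2dx\le\frac9{\pi^2}\int u'^2dx\le\int u'^2dx.
\ee
Both lower bounds follow.

Next, let $X'$ be an open interval with compact closure in $X$. The form $u\mapsto\omega(u^2)$ is sequentially weakly continuous on $H_0^1(X')$. If the supremum of $\omega(u^2)/\int u'^2dx$ over this space is positive, say $1/\lambda$, then it is attained, and a maximizer solves $-u''=\lambda u\omega$ on $X'$. Proposition \ref{prop:up}, applied to a component of $\{u\ne0\}$, gives an interval $I$ with $9I\subseteq X'$ and $1/\lambda\le K\mu_+(I)$. Thus
\be\label{eq:local}
\omega(u^2)\le K\sup_{9I\subseteq X'}\mu_+(I)\int u'^2dx,\qquad u\in H^1_0(X').
\ee
This proves the upper bound for $\kappa=0$.

For $\kappa>0$, let $\zeta_j(x)=\cos(\frac\pi2(\kappa x-j))$ if $|\kappa x-j|\le1$, and $\zeta_j(x)=0$ otherwise. Then $\sum_j\zeta_j^2=1$ and $\sum_j\zeta_j'^2=\pi^2\kappa^2/4$. Each function $\zeta_ju$ is supported in an interval of length $2/\kappa$, so \eqref{eq:local} yields
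\[
\omega(u^2)=\sum_j\omega\big((\zeta_ju)^2\big)\le K\mu^*(\kappa)\int\Big(u'^2+\frac{\pi^2}4\kappa^2u^2\Big)dx.\qedhere
\]
\end{proof}

\begin{corollary}
The form $\int u'^2dx-\lambda\,\omega(u^2)$ on $H^1_{\mathrm c}(X)$ is bounded from below in $L^2(X)$
\begin{enumerate}[label=\emph{(\roman*)}, ref=(\roman*), leftmargin=*, widest=ii]
\item for some $\lambda>0$ if and only if $\mu^*(1)<\infty$,
\item for all $\lambda>0$ if and only if $\mu^*(\kappa)\to0$ as $\kappa\to\infty$.
\end{enumerate}
\end{corollary}

\begin{proof}
The form is bounded from below precisely when $\lambda\beta(\kappa)\le1$ for some $\kappa\ge1$. Moreover, $\beta(\kappa)\le\beta(1)\le\kappa^2\beta(\kappa)$ for $\kappa\geq1$. It remains to apply Theorem \ref{th:hardy}.
\end{proof}

\begin{remark}
For $\omega\ge0$, inequality \eqref{eq:hardy} is covered by \cite{kk,muck}. With $|\omega(u^2)|$ on the left-hand side, it was characterized by V.\ G.\ Maz'ya and I.\ E.\ Verbitsky, in all dimensions (see \cite{mv1,mv2}). For the one-sided inequality, the criteria in \cite{jmv,mv3} ask for a solution of a Riccati inequality, whereas $\mu^*(\kappa)$ is computed directly from $\omega$.
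\end{remark}

\subsection{Negative eigenvalues}

For $\kappa\ge0$, let $\cN(\kappa)$ be the supremum of the dimensions of the subspaces of $H^1_{\mathrm c}(X)$ on which the form
\be\label{eq:form}
\int_X\big(u'^2+\kappa^2u^2\big)dx-\omega(u^2)
\ee
is negative definite. When the form is semibounded and closable, $\cN(\kappa)$ is the dimension of the spectral subspace of $(-\infty,-\kappa^2)$ for the Dirichlet realization of $-d^2/dx^2-\omega$. For $s>0$, let $\cM(\kappa,s)$ be the supremum of the numbers of admissible intervals $I$ with pairwise disjoint triples such that $\kappa|I|\le1$ and $\mu_+(I)>s$.

\begin{theorem}\label{th:neg}
For all $\kappa\ge0$ we have
\[
\cM(\kappa,8)\le\cN(\kappa)\le\cM\Big(\kappa,\frac1{4K}\Big).
\]
\end{theorem}

\begin{proof}
If $\kappa|I|\le1$ and $\mu_+(I)>8$, then \eqref{eq:test} holds with some $\lambda<1/2$. So \eqref{eq:form} is negative at a function in $H^1_0(3I)$. The form is diagonal on such functions for disjoint triples, and the first inequality follows.

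Now suppose that \eqref{eq:form} is negative definite on a subspace of finite dimension $k$. This subspace lies in $H_0^1(X')$ for some open interval $X'$ with compact closure in $X$. Let $u$ be a non-trivial real solution of $-u''=(\omega-\kappa^2)u$ which vanishes at the left endpoint of $X'$, and let $n$ be the number of its zeros in $X'$.

These zeros divide $X'$ into $n+1$ intervals. On each of them, $g=u'/u$ is locally square integrable and satisfies $\omega-\kappa^2=-g'-g^2$. For $f$ with compact support in such an interval, the form \eqref{eq:form} therefore equals $\int(f'-gf)^2dx\ge0$. By density, the form is non-negative on all functions in $H^1_0(X')$ which vanish at the $n$ zeros. Hence $n\ge k$.

We have thus found $k$ disjoint intervals at both ends of which $u$ vanishes. On each of them $\omega(u^2)=\int(u'^2+\kappa^2u^2)dx$, so the best constant in \eqref{eq:hardy} for that interval is at least one. By Theorem \ref{th:hardy}, each of them contains the triple of an interval $I$ with $\kappa|I|\le1$ and $\mu_+(I)>1/(4K)$.
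\end{proof}

\begin{remark}
Replacing $\omega$ by $\lambda\omega$ multiplies $\mu_+$ by $\lambda$. So Theorem \ref{th:neg} determines the counting function of the negative spectrum up to an absolute factor in the coupling constant. It does not decide what happens at a critical coupling. Integration in $\kappa$ gives bounds from both sides for all Riesz means, as were obtained for non-negative $\omega$ in \cite{nw}. The case $X=\R$, $\kappa=1/2$ determines, up to an absolute factor, each positive eigenvalue of the isospectral problem $-f''+\frac14f=z\,f\,\omega$ of the Camassa--Holm equation.
\end{remark}

\appendix

\section{Approximation by monotone functions}\label{app}

The following formula is well known in the theory of isotonic regression (see, e.g., \cite[Chapter 1]{bbbb}). We give the short proof in the form that we need.

\begin{lemma}\label{lem:iso}
Let $f\in L^2(\alpha,\beta)$ be real, where $(\alpha,\beta)$ is bounded. Put $F(x)=\int_\alpha^xf$, and let $\hat F$ be the least concave majorant of $F$ on $[\alpha,\beta]$. Let $J_i$ be the components of $\{\hat F>F\}$, and let $f_i$ be the mean of $f$ over $J_i$. Then
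\[
\inf_w\int_\alpha^\beta(f-w)^2dx=\sum_i\int_{J_i}(f-f_i)^2dx,
\]
where $w$ runs through all bounded non-increasing functions. The infimum vanishes if and only if $f$ agrees almost everywhere with a non-increasing function.
\end{lemma}

\begin{proof}
The function $\hat F$ is absolutely continuous, agrees with $F$ at $\alpha$ and $\beta$, and is affine on each $J_i$. Its derivative $g$ is non-increasing, equals $f_i$ on $J_i$, and equals $f$ almost everywhere outside these intervals. Hence $g\in L^2$ and $\int(f-g)g\,dx=0$. For bounded non-increasing $w$, integration by parts gives
\[
\int(f-g)w\,dx=\int(\hat F-F)\,dw\le0.
\]
Therefore
\[
\|f-w\|^2=\|f-g\|^2+\|g-w\|^2-2\int(f-g)w\,dx\ge\|f-g\|^2.
\]
Truncations of $g$ show that the infimum equals $\|f-g\|^2$. Both claims follow.
\end{proof}

\end{document}
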